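\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}

\def\bR{{\mathbb{R}}}
\def\bZ{{\mathbb{Z}}}
\def\bF{{\mathbb{F}}}
\def\cH{{\mathscr{H}}}
\def\cK{{\mathscr{K}}}
\def\cT{{\mathscr{T}}}
\def\ve{\varepsilon}
\def\uD{\underline{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\Tan}{Tan}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A topological characterization of rectifiable measures]{A characterization of $n$-rectifiable measures by the topology of their tangents}
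\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Azzam and Mourgoglou showed that a doubling measure with connected support and positive lower $1$-density is $1$-rectifiable. We find a topological hypothesis that does the work of connectedness in every dimension. A pointwise doubling measure on a complete separable metric space is $n$-rectifiable and absolutely continuous with respect to $\cH^{n}$ if and only if, at almost every point, its lower $n$-density is positive and finite and all of its tangent spaces are \emph{homeomorphic} to $\bR^{n}$. It is enough that the tangents have topological dimension $n$ and no reduced \v{C}ech cohomology below degree $n$, and none of these degrees can be left out. This removes all metric assumptions on the tangents from the rectifiability criteria of Marstrand, Mattila and Bate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

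Let $(X,d)$ be a complete separable metric space and $\mu$ a Borel measure on $X$ that is finite on bounded sets. Writing $B(x,r)$ for the closed ball, we call $\mu$ \emph{pointwise doubling} if
\[
\limsup_{r\to0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty\quad\text{for $\mu$-a.e. }x,
\]
and for an integer $n\geq1$ its \emph{lower $n$-density} is
\[
\uD^{n}(\mu,x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^{n}}.
\]
In \cite{AM}, Azzam and Mourgoglou prove that a doubling measure with connected support is $1$-rectifiable exactly when its lower $1$-density is positive almost everywhere. This accounts for the doubling measures on $\bR^{d}$ that Garnett, Killip, and Schul \cite{GKS} found living on curves of finite length. No flatness is assumed in this theorem: a bound on mass and a qualitative topological condition already produce Lipschitz curves. It is natural to ask whether topology can produce Lipschitz surfaces in the same way.

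\begin{definition}
A Borel set $E\subseteq X$ is \emph{$(\mu,n)$-rectifiable} if $\mu$-almost all of it is covered by countably many Lipschitz images of subsets of $\bR^{n}$. If this holds for the Hausdorff measure $\cH^{n}$ in place of $\mu$, then $E$ is \emph{$n$-rectifiable}. If $E$ meets every such image in an $\cH^{n}$-null set, it is \emph{purely $n$-unrectifiable}.
\end{definition}

For $n\geq2$ the topology of the support says little, since a metric $n$-sphere of finite $\cH^{n}$-measure need not be rectifiable \cite[Appendix]{SW}. Density alone does not suffice either: Bate \cite{Bate25} has constructed a purely $2$-unrectifiable space in which every ball has the same $\cH^{2}$-measure as a Euclidean disc of the same radius. The classical criterion looks instead at the blow-ups of the measure.

\begin{definition}
Let $x\in\supp\mu$ and $r_{i}\to0$. Suppose that $\iota_{i}$ are isometric embeddings of the spaces $(X,d/r_{i})$ into one complete separable metric space, that $\iota_{i}(x)\to y$, and that the measures $(\iota_{i})_{\#}\mu/\mu(B(x,r_{i}))$ converge to a boundedly finite measure $\nu$ when tested against bounded continuous functions of bounded support. Then $Y=\supp\nu$, with base point $y$, is a \emph{tangent space of $\mu$ at $x$ along $(r_{i})$}. The family of all tangent spaces at $x$ is denoted by $\Tan(\mu,x)$. The tangent spaces of a set $E$ with $\cH^{n}(E)<\infty$ are those of $\cH^{n}|_{E}$.
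\end{definition}

In $\bR^{d}$ these correspond to the supports of the tangent measures of Preiss \cite{Preiss}. The Marstrand--Mattila criterion \cite[Chapter 16]{Mattila} says that a subset of $\bR^{d}$ with finite $\cH^{n}$-measure and positive lower density is rectifiable if its tangents are $n$-planes. Bate extended it to metric spaces and relaxed the flatness.

\begin{theorem}[\cite{Bate22}]\label{t:bate}
Let $E\subseteq X$ be a Borel set with $\cH^{n}(E)<\infty$ and $\uD^{n}(\cH^{n}|_{E},x)>0$ for $\cH^{n}$-a.e. $x\in E$. Then $E$ is $n$-rectifiable if and only if for $\cH^{n}$-a.e. $x\in E$ there is $K_{x}$ such that every tangent space of $E$ at $x$ is $K_{x}$-bi-Lipschitz equivalent to $\bR^{n}$.
\end{theorem}

When $n=1$, Bate and Valentine \cite{BV} showed that it suffices for the tangents to be connected. For $n\geq2$, rectifiability is known to follow from \emph{quantitative} topology. For instance, Basso, Marti, and Wenger \cite{BMW} obtain it for linearly locally contractible metrics of finite volume on closed oriented smooth manifolds. From qualitative topology, David and Le Donne \cite{DL} obtain one rectifiable piece in a compact space of topological dimension $n$ with finite $\cH^{n}$-measure and positive lower density.

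We show that qualitative topological information on the tangents is enough in every dimension. Fix any field $\bF$, and call a space \emph{$(n-1)$-acyclic} if its reduced \v{C}ech cohomology with coefficients in $\bF$ vanishes in degrees $0,\dots,n-1$. Thus $0$-acyclic means connected, and a contractible space is $(n-1)$-acyclic for all $n$. We write $\dim$ for topological dimension.

\begin{theorem}[Main Theorem]
Let $\mu$ be a pointwise doubling measure on a complete separable metric space $X$, let $n\geq1$, and let $E\subseteq X$ be Borel. The following are equivalent.
\begin{enumerate}[\upshape(A)]
\item $E$ is $(\mu,n)$-rectifiable and $\mu|_{E}\ll\cH^{n}$.
\item For $\mu$-a.e. $x\in E$, we have $0<\uD^{n}(\mu,x)<\infty$ and every tangent space of $\mu$ at $x$ is homeomorphic to $\bR^{n}$.
\item For $\mu$-a.e. $x\in E$, we have $\uD^{n}(\mu,x)>0$, every tangent space of $\mu$ at $x$ is $(n-1)$-acyclic, and there is a tangent space $Y$ with $\dim Y\geq n$ along some sequence $(r_{i})$ satisfying
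\begin{equation}\label{e:bounded}
\sup_{i}\frac{\mu(B(x,r_{i}))}{r_{i}^{n}}<\infty.
\end{equation}
\end{enumerate}
\end{theorem}

Nothing is assumed about the homeomorphisms in (B), and the tangents in (C) need not be manifolds or even locally connected. Absolute continuity and finiteness of the upper density are conclusions. Unlike \cite{AM}, we make no assertion about points of infinite lower density. For sets, \eqref{e:bounded} is automatic and the result reads as follows.

\begin{corollary}\label{c:sets}
Let $E\subseteq X$ be a Borel set with $\cH^{n}(E)<\infty$ and $\uD^{n}(\cH^{n}|_{E},x)>0$ for $\cH^{n}$-a.e. $x\in E$. Each of the following conditions, imposed at $\cH^{n}$-a.e. $x\in E$, is equivalent to the $n$-rectifiability of $E$.
\begin{enumerate}[\upshape(1)]
\item Every tangent space at $x$ is homeomorphic to $\bR^{n}$.
\item The tangent spaces at $x$ are homotopy equivalent to one another, and one of them has dimension at least $n$.
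\item Every tangent space at $x$ is $(n-1)$-acyclic, and one of them has dimension at least $n$.
\end{enumerate}
\end{corollary}

This contains the sufficiency in Theorem \ref{t:bate}. For $n=1$ the dimension condition in (3) follows from connectedness, and we recover the theorem of \cite{BV}. To our knowledge the corollary is new for $n\geq2$ even when $X=\bR^{n+1}$.

The hypotheses are sharp. Positive lower density is needed even when the tangents are planes \cite[5.8--5.9]{Preiss}. For $n\geq2$ the dimension condition is needed, as the interval with metric $|s-t|^{1/n}$ shows. Finally, cohomology must be excluded in each degree.

\begin{proposition}\label{p:example}
Let $0\leq k\leq n-1$. There is a compact, Ahlfors $n$-regular, purely $n$-unrectifiable set $E\subseteq\bR^{n+1}$ such that, at $\cH^{n}$-a.e. point, every tangent space has dimension $n$ and has vanishing reduced cohomology in all degrees other than $k$.
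\end{proposition}

The proof of the Main Theorem has two main steps. First, in a compact family of spaces that is invariant under scaling and change of base point, acyclicity improves itself to a linear filling inequality (Lemma \ref{l:family}). This lets us subdivide discrete $n$-chains near a set $G$ of positive measure. Second, by subdividing a chain of nonzero degree over a point $p\in\bR^{n}$, we show that a Lipschitz map either attains $p$ or comes close to $p$ at a hole of $G$ (Lemma \ref{l:cover}). No surface is ever parametrized.

We borrow two ideas. Paying for holes with the lower density bound is the mechanism of \cite{AM}. Proving that Lipschitz images are stably large, and then appealing to the perturbation theorem of \cite{Bate20}, is the strategy of \cite{Bate22} and \cite{DL}.

\section{Proof of the Main Theorem: Necessity}

We define $\cH^{n}$ using sums of $n$th powers of diameters. The Lebesgue differentiation theorem holds for pointwise doubling measures \cite[Section 3.4]{HKST}. In particular, $\mu$-a.e. point $x$ of a Borel set $F$ is a \emph{density point} of $F$, meaning $\mu(B(x,r)\setminus F)=o(\mu(B(x,r)))$ as $r\to0$. We also use the following result of Kirchheim.

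\begin{theorem}[{\cite[Lemma 4 and Theorem 7]{Kirchheim}}]\label{t:kirchheim}
A Lipschitz image of a subset of $\bR^{n}$ in a complete metric space is covered, up to an $\cH^{n}$-null set, by countably many bi-Lipschitz images of compact subsets of $\bR^{n}$.
\end{theorem}

Call a compact set $C\subseteq X$ \emph{admissible} if there are $D,r_{0}>0$ such that
\begin{equation}\label{e:adm}
\mu(B(x,2r))\leq D\mu(B(x,r))\quad\text{and}\quad\mu(B(x,r))\geq r^{n}/D
\end{equation}
for all $x\in C$ and $0<r<r_{0}$. By inner regularity, a Borel set on which $\uD^{n}(\mu,\cdot)>0$ is a countable union of admissible sets together with a $\mu$-null set. If $C$ is admissible, $F\subseteq C$, and $x$ is a density point of $F$, then
\begin{equation}\label{e:close}
\dist(v,F)=o(d(v,x))\quad\text{as $v\to x$ in $C$}.
\end{equation}
Indeed, for fixed $\ve\in(0,1)$ the ball $B(v,\ve d(v,x))$ carries a fixed proportion of the measure of $B(x,2d(v,x))$, so it meets $F$ when $v$ is close to $x$.

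Pointed proper metric spaces $(Y_{i},y_{i})$ \emph{converge} to $(Y,y)$ in the Gromov--Hausdorff sense if they can be placed isometrically in a common space so that $y_{i}\to y$ and, for all $R,\ve>0$ and all large $i$, the part of either of $Y_{i},Y$ inside $B(y,R)$ lies within distance $\ve$ of the other. On isometry classes, this convergence comes from a separable metric. The next lemma collects facts that go back to \cite{Preiss,LeDonne,Bate22}. We prove it in the appendix.

\begin{lemma}\label{l:tangents}
Let $C$ be admissible. The following hold for $\mu$-a.e. $x\in C$.
\begin{enumerate}[\upshape(1)]
\item Every sequence $r_{i}\to0$ has a subsequence along which $\mu$ has a tangent space at $x$. A tangent space along $(r_{i})$ is proper and is the limit of $(C,d/r_{i},x)$.
\item $\Tan(\mu,x)$ is compact, and it is invariant under rescaling and under change of base point.
\item If $Y=\supp\nu$ is a tangent space along a sequence satisfying \eqref{e:bounded}, then $\nu$ is doubling on $Y$, and there is $c>0$ with $\nu(B(u,s))\geq cs^{n}$ for all $u\in Y$ and $s>0$.
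\end{enumerate}
\end{lemma}

\begin{remark}\label{r:flat}
Let $g$ be a bi-Lipschitz map from a compact set $\Omega\subseteq\bR^{n}$ onto $F$, and let $a$ be a Lebesgue density point of $\Omega$. The sets $(\Omega-a)/r$ converge to $\bR^{n}$ as $r\to0$. By the Arzel\`a--Ascoli argument, every limit of $(F,d/r_{i},g(a))$ with $r_{i}\to0$ is bi-Lipschitz equivalent to $\bR^{n}$.
\end{remark}

\begin{proposition}\label{p:nec}
In the Main Theorem, {\upshape(A)} implies {\upshape(B)}, and {\upshape(B)} implies {\upshape(C)}.
\end{proposition}

\begin{proof}
Assume (A). By Theorem \ref{t:kirchheim}, $\mu$-almost all of $E$ is covered by countably many sets $F=g(\Omega)\subseteq E$ as in Remark \ref{r:flat}. The image of $\mu|_{F}$ under $g^{-1}$ has an integrable density $h$. For $\mu$-a.e. $x=g(a)\in F$, the point $x$ is a density point of $F$, and $a$ is both a density point of $\Omega$ and a Lebesgue point of $h$ with $0<h(a)<\infty$. At such points $\mu(B(x,r))$ is comparable to $r^{n}$ for small $r$. Subdividing $F$, we may therefore take it to be admissible. Now Lemma \ref{l:tangents}(1) and Remark \ref{r:flat} give (B).

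If (B) holds, choose a sequence $(r_{i})$ realizing $\uD^{n}(\mu,x)$. By Lemma \ref{l:tangents}(1) there is a tangent space along a subsequence, and (C) follows.
\end{proof}

\section{Proof of the Main Theorem: Sufficiency}

The implication from (C) to (A) reduces to the following lemma.

\begin{lemma}\label{l:reduction}
Let $C$ be an admissible set with $\mu(C)>0$, and suppose {\upshape(C)} holds with $E=C$. Then $C$ is not purely $n$-unrectifiable.
\end{lemma}

Before the reduction, we note a standard estimate. Suppose $\lambda$ is a boundedly finite Borel measure and $S$ is a compact set with
\begin{equation}\label{e:lower}
\lambda(B(x,r))\geq cr^{n}\quad\text{for all $x\in S$ and $0<r<r_{0}$}.
\end{equation}
Given $F\subseteq S$ and an open set $U\supseteq F$, apply the $5r$-covering theorem to small balls centered on $F$ and contained in $U$. This gives $\cH^{n}(F)\leq10^{n}c^{-1}\lambda(U)$, and hence
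\begin{equation}\label{e:H<mu}
\cH^{n}|_{S}\leq10^{n}c^{-1}\lambda.
\end{equation}

\begin{proof}[Proof that {\upshape(C)} implies {\upshape(A)}, using Lemma \ref{l:reduction}]
We may assume $E$ is admissible, so that $\cH^{n}(E)<\infty$ by \eqref{e:H<mu}. Then $E$ is the union of an $n$-rectifiable Borel set and a purely $n$-unrectifiable Borel set $P$. Let $N\subseteq E$ be an $\cH^{n}$-null Borel set carrying the singular part of $\mu|_{E}$ with respect to $\cH^{n}|_{E}$. Every compact subset of $P\cup N$ is admissible and purely $n$-unrectifiable, so it is $\mu$-null by Lemma \ref{l:reduction}. Hence $\mu(P\cup N)=0$, which gives (A).
\end{proof}

The remainder of this section proves Lemma \ref{l:reduction}. Pure unrectifiability enters only through the following theorem of Bate.

\begin{theorem}[{\cite[Theorem 1.1]{Bate20}}]\label{t:perturb}
Let $S$ be a compact, purely $n$-unrectifiable metric space with $\cH^{n}(S)<\infty$ and $\uD^{n}(\cH^{n}|_{S},x)>0$ for $\cH^{n}$-a.e. $x\in S$. Then every $1$-Lipschitz map $S\to\bR^{n}$ is a uniform limit of $1$-Lipschitz maps whose images have Lebesgue measure zero.
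\end{theorem}

\begin{remark}\label{r:applies}
Both hypotheses on $\cH^{n}|_{S}$ hold if \eqref{e:lower} holds for some pointwise doubling measure $\lambda$. Indeed, by \eqref{e:H<mu} we have $\cH^{n}|_{S}=h\lambda$ with $h$ bounded. The differentiation theorem gives $\uD^{n}(\cH^{n}|_{S},x)\geq ch(x)>0$ for $\cH^{n}$-a.e. $x\in S$.
\end{remark}

The first consequence is the observation of David and Le Donne \cite{DL}, applied to a tangent space.

\begin{lemma}\label{l:piece}
Let $Y$ be as in Lemma \ref{l:tangents}(3), and suppose $\dim Y\geq n$. Then $Y$ contains a bi-Lipschitz image of a compact set $\Omega\subseteq\bR^{n}$ of positive measure.
\end{lemma}

\begin{proof}
By the sum theorem \cite[Theorem III 2]{HW}, some closed ball $S\subseteq Y$ has $\dim S\geq n$. By \cite[Theorem VI 2]{HW}, some continuous map $f:S\to\bR^{n}$ has a stable value $p$. That is, there is $\ve>0$ such that every continuous map within $3\ve$ of $f$ attains $p$. Adding constants, we see that the image of every continuous map within $2\ve$ of $f$ contains $B(p,\ve)$. Since $S$ is compact, some Lipschitz map lies within $\ve$ of $f$, and this map is not a uniform limit of continuous maps with null images. By Theorem \ref{t:perturb} and Remark \ref{r:applies}, $S$ is not purely $n$-unrectifiable. Now apply Theorem \ref{t:kirchheim}.
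\end{proof}

We will work with Vietoris chains. A \emph{$k$-simplex} in a metric space $Z$ is any tuple $\sigma=(v_{0},\dots,v_{k})\in Z^{k+1}$, and a \emph{$k$-chain} is a finite $\bF$-linear combination of $k$-simplices. The boundary is
\[
\partial\sigma=\sum_{j=0}^{k}(-1)^{j}(v_{0},\dots,\widehat{v_{j}},\dots,v_{k}).
\]
We use the augmented complex: the $(-1)$-chains are the elements of $\bF$, and $\partial v=1$ for a point $v$. Chain maps are always the identity in degree $-1$. For a chain $c$, let $V(c)$ be the set of vertices of the simplices occurring in $c$, and let $\mesh c$ be the largest of their diameters. We say that $c$ \emph{lies in} any set containing $V(c)$. A map of points induces a chain map, denoted by the same letter. If $z$ is a cycle, then the \emph{cone} $v*z$, obtained by placing $v$ in front of each simplex, has boundary $z$.

The next two lemmas are versions of the method of acyclic carriers. Let $N_{t}(\sigma)$ denote the set of points within distance $t$ of some vertex of $\sigma$.

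\begin{lemma}\label{l:homotopy}
Let $\cK$ be a family of simplices closed under taking faces. Let $S$ be a chain map defined on the span of $\cK$ such that $S\sigma$ lies in $N_{t}(\sigma)$ for all $\sigma\in\cK$. Then there is a linear map $H$ such that $H\sigma$ lies in $N_{t}(\sigma)$ and
\[
\sigma-S\sigma=\partial H\sigma+H\partial\sigma\quad\text{for all }\sigma\in\cK.
\]
In particular, a cycle $z$ in the span of $\cK$ satisfies $z-Sz=\partial Hz$ and $\mesh Hz\leq\mesh z+2t$.
\end{lemma}

\begin{proof}
Let $H=0$ in degree $-1$. Once $H$ is defined on the faces of $\sigma$, the chain $\sigma-S\sigma-H\partial\sigma$ is a cycle lying in $N_{t}(\sigma)$. Let $H\sigma$ be its cone from a vertex of $\sigma$.
\end{proof}

\begin{definition}
Let $\Lambda\geq1$ and $\eta\geq0$. We say $Z$ has \emph{$(\Lambda,\eta)$-fillings in degree $k$ at $(x,s)$} if the following holds whenever $0<\delta\leq s$ and $\delta\geq\eta s$. Every $k$-cycle of mesh at most $\delta$ lying in $B(x,s)$ is the boundary of a chain of mesh at most $\Lambda\delta$ lying in $B(x,\Lambda s)$.
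\end{definition}

For $G\subseteq Z$, let $\cK_{m}(G,r)$ be the family of simplices of dimension at most $m$ and diameter at most $r$ all of whose vertices $v$ satisfy $\dist(v,G)<r$.

\begin{lemma}\label{l:subdivide}
For $\Lambda\geq1$ there is $A=A(n,\Lambda)\geq1$ with the following property. Let $0\leq m\leq n$, and let $r,\delta>0$ satisfy $\eta Ar\leq\delta\leq\Lambda^{-n}r$. Suppose $Z$ has $(\Lambda,\eta)$-fillings in all degrees $0\leq k<m$ at $(x,s)$ whenever $x\in G$ and $s\leq Ar$. Then there is a chain map $S$ on the span of $\cK_{m}(G,r)$ such that, for each simplex $\sigma=(v_{0},\dots,v_{j})$ of this family,
\begin{enumerate}[\upshape(1)]
\item $S\sigma=\sigma$ if $\diam\sigma\leq\delta$,
\item $\mesh S\sigma\leq\Lambda^{n}\delta$, and
\item $S\sigma$ lies in $B(v_{0},Ar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a_{0}=0$, $a_{j}=\Lambda(a_{j-1}+2)+1$, and $A=a_{n}$. We define $S$ on $j$-simplices by induction so that $S\sigma$ has mesh at most $\Lambda^{j}\delta$ and lies in $B(v_{0},a_{j}r)$.

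If $\diam\sigma\leq\delta$, let $S\sigma=\sigma$. This covers $j=0$ and is compatible with taking faces. Otherwise choose $x\in G$ with $d(x,v_{0})<r$, and let $s=(a_{j-1}+2)r\leq Ar$. The chain $S\partial\sigma$ is a $(j-1)$-cycle lying in $B(x,s)$. Its mesh is at most $\Lambda^{j-1}\delta$, and $\eta s\leq\Lambda^{j-1}\delta\leq s$. It therefore bounds a chain of mesh at most $\Lambda^{j}\delta$ lying in $B(x,\Lambda s)\subseteq B(v_{0},a_{j}r)$. Let $S\sigma$ be this chain.
\end{proof}

We can now pass from qualitative to quantitative topology.

\begin{lemma}\label{l:family}
Let $\cT$ be a compact family of pointed proper metric spaces that is invariant under rescaling and change of base point. Suppose all its members are $(n-1)$-acyclic. Then there is $\Lambda$ such that every $Y\in\cT$ has $(\Lambda,0)$-fillings in degrees $0,\dots,n-1$ at $(y,s)$ for all $y\in Y$ and $s>0$.
\end{lemma}

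\begin{proof}
Let $0\leq k\leq n-1$, and assume the conclusion holds in degrees less than $k$ with constant $\Lambda$. For $k=0$ this is vacuous, and we take $\Lambda=1$. Put $A=A(n,\Lambda)$, $A_{1}=2A+1$, and $A_{2}=2A_{1}+1$. Lemma \ref{l:subdivide} is available in each $Y\in\cT$ with $G=Y$, $m=k$, and $\eta=0$. We obtain fillings in degree $k$ in four steps.

\begin{enumerate}[(a)]
\item \emph{Every $k$-cycle $z$ of mesh at most $\delta$ in $Y\in\cT$ bounds a chain of mesh at most $A_{1}\delta$.}

Let $z_{0}=z$. Given a cycle $z_{j}$ of mesh at most $r=2^{-j}\delta$, let $z_{j+1}=Sz_{j}$, where $S$ comes from Lemma \ref{l:subdivide} with parameters $r$ and $\Lambda^{-n}r/2$. Then $\mesh z_{j+1}\leq r/2$. By Lemma \ref{l:homotopy}, $z_{j}-z_{j+1}$ bounds a chain of mesh at most $A_{1}\delta$. All the $z_{j}$ lie in the compact set $Q$ of points within $2A\delta$ of $V(z)$.

Suppose the claim fails. Then there is a linear functional $\varphi$ on $k$-chains with $\varphi(z)=1$ that vanishes on the boundaries of all chains of mesh at most $A_{1}\delta$. Thus $\varphi(z_{j})=1$ for all $j$. Viewed as a function on $Y^{k+1}$, $\varphi$ has a coboundary that vanishes on all small simplices, so it defines an Alexander--Spanier cocycle. On metric spaces, Alexander--Spanier and \v{C}ech cohomology agree \cite[Chapter 6]{Spanier}. By acyclicity, there are a functional $\psi$ on $(k-1)$-chains and an open cover of $Y$ such that $\varphi(\sigma)=\psi(\partial\sigma)$ whenever $\sigma$ lies in a member of the cover. Once $\mesh z_{j}$ is less than a Lebesgue number of this cover on $Q$, we get $\varphi(z_{j})=\psi(\partial z_{j})=0$, a contradiction.

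\item \emph{For each $M$ there is $R$ such that, for all $Y\in\cT$, $y\in Y$, and $\delta>0$, every $k$-cycle of mesh at most $\delta$ in $B(y,M\delta)$ bounds a chain of mesh at most $A_{2}\delta$ in $B(y,R\delta)$.} The point is that $A_{2}$ does not depend on $M$.

By invariance we may take $\delta=1$ and let $y$ be the base point. If the claim fails, there are $(Y_{i},y_{i})\in\cT$ and $k$-cycles $z_{i}$ of mesh at most $1$ in $B(y_{i},M)$ that bound no chain of mesh at most $A_{2}$ in $B(y_{i},i)$. We may assume $(Y_{i},y_{i})\to(Y,y)\in\cT$ inside a common space.

Let $W$ be a finite $\frac14$-net of the ball $B(y,M+1)$ of $Y$. The $k$-cycles of mesh at most $2$ lying in $W$ form a finite-dimensional vector space. Applying (a) to a basis, we find a finite set $W'$ with $W\subseteq W'\subseteq Y$ such that each of these cycles bounds a chain of mesh at most $2A_{1}$ lying in $W'$.

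For large $i$ there are maps $\alpha:Y_{i}\cap B(y_{i},M)\to W$ and $\beta:W'\to Y_{i}$ that move points by at most $\frac12$. Then $\mesh\alpha z_{i}\leq2$, so $\alpha z_{i}=\partial w$ for a chain $w$ as above. Lemma \ref{l:homotopy}, with $S=\beta\alpha$ and $t=1$, gives
\[
z_{i}=\partial(\beta w+Hz_{i}).
\]
The chain in parentheses has mesh at most $\max\{2A_{1}+1,3\}=A_{2}$. It lies in a ball about $y_{i}$ whose radius does not depend on $i$. This is a contradiction for large $i$.

\item Let $\theta=(2A_{2}\Lambda^{n})^{-1}$, and let $R$ correspond to $M=2A_{2}(A+1)$. \emph{If $w$ is a $(k+1)$-chain with $\mesh w\leq r$ and $\mesh\partial w\leq\theta r$, then there is a chain $w'$ with $\partial w'=\partial w$ and $\mesh w'\leq r/2$ that lies within $Rr$ of $V(w)$.}

Take $S$ from Lemma \ref{l:subdivide} with parameters $r$ and $\theta r$, and write $w=\sum c_{\sigma}\sigma$. For each $\sigma=(v_{0},\dots,v_{k+1})$ in this sum, $S\partial\sigma$ is a $k$-cycle of mesh at most $r/(2A_{2})$ in $B(v_{0},(A+1)r)$. By (b), it bounds a chain $w_{\sigma}$ of mesh at most $r/2$ in $B(v_{0},Rr)$. Set $w'=\sum c_{\sigma}w_{\sigma}$. Then $\partial w'=S\partial w$, and this equals $\partial w$ by Lemma \ref{l:subdivide}(1).

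\item Let $z$ be a $k$-cycle of mesh at most $\delta\leq s$ in $B(y,s)$. The cone $y*z$ has mesh at most $s$. Starting from it, apply (c) with $r=s,s/2,s/4,\dots$ for as long as $\theta r\geq\delta$. We end with a chain of mesh at most $\delta/\theta$ that has boundary $z$ and lies in $B(y,(1+2R)s)$.
\end{enumerate}

Hence the conclusion holds in all degrees up to $k$ with constant $\max\{\Lambda,\theta^{-1},1+2R\}$. This completes the induction.
\end{proof}

From now on, $C$ is as in Lemma \ref{l:reduction}, and chains are taken in the metric space $C$ unless another space is named.

\begin{lemma}\label{l:good}
There are $G\subseteq C$ with $\mu(\overline{G})>0$ and constants $A\geq1$, $\rho_{0}>0$ with the following property. For each $0<r\leq\rho_{0}$ there is a chain map $S_{r}$ on the span of $\cK_{n}(G,r)$ such that $S_{r}\sigma$ has mesh at most $r/2$ and lies in $N_{Ar}(\sigma)$ for all $\sigma\in\cK_{n}(G,r)$.
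\end{lemma}

\begin{proof}
For $\mu$-a.e. $x\in C$, Lemma \ref{l:tangents} shows that Lemma \ref{l:family} applies to $\Tan(\mu,x)$. Let $\Lambda=\Lambda(x)$ be the resulting constant, which we take to be an integer. Put $A=A(n,3\Lambda)$ and $\eta=(2A(3\Lambda)^{n})^{-1}$. We claim there is $s_{0}(x)>0$ such that $C$ has $(3\Lambda,\eta)$-fillings in all degrees less than $n$ at $(x,s)$ for all $s\leq s_{0}(x)$.

If not, this fails along a sequence $s_{i}\to0$, and we may assume that $C_{i}=(C,d/s_{i},x)$ converges to some $(Y,y)\in\Tan(\mu,x)$ inside a common space. For large $i$ the base points are within $\eta/2$ of each other, and there are maps
\[
\alpha:C_{i}\cap B(x,1)\to Y\cap B(y,2),\qquad\beta:Y\cap B(y,2\Lambda)\to C_{i}
\]
that move points by at most $\eta/2$. Let $z$ be a cycle of degree less than $n$ in $C_{i}\cap B(x,1)$ with $\mesh z\leq\delta$, where $\eta\leq\delta\leq1$. Then $\mesh\alpha z\leq2\delta$, so $\alpha z$ bounds a chain $w$ of mesh at most $2\Lambda\delta$ in $Y\cap B(y,2\Lambda)$. Lemma \ref{l:homotopy}, with $S=\beta\alpha$ and $t=\eta$, gives $z=\partial(\beta w+Hz)$. This filling has mesh at most $3\Lambda\delta$ and lies in $C_{i}\cap B(x,3\Lambda)$. That contradicts the choice of $s_{i}$ and proves the claim.

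For some integers $\Lambda$ and $j$, the set $G$ of points with $\Lambda(x)=\Lambda$ and $s_{0}(x)\geq1/j$ has positive outer measure. Let $\rho_{0}=1/(jA)$, and apply Lemma \ref{l:subdivide} with constant $3\Lambda$, $m=n$, and $\delta=\eta Ar=(3\Lambda)^{-n}r/2$.
\end{proof}

For a map $f:C\to\bR^{n}$, let $f_{\#}(v_{0},\dots,v_{k})$ be the affine singular simplex in $\bR^{n}$ with vertices $f(v_{0}),\dots,f(v_{k})$. Extended linearly, $f_{\#}$ commutes with boundaries. Fix $G$, $A$, and $\rho_{0}$ as in Lemma \ref{l:good}, and put $K=2A+2$. If $f$ is $1$-Lipschitz, we say that an $n$-chain $c$ \emph{covers $p\in\bR^{n}$ at scale $\rho$} if
\begin{enumerate}[(i)]
\item $\mesh c\leq\rho$,
\item $|f(v)-p|\geq K\rho$ for all $v\in V(\partial c)$, and
\item the class $[f_{\#}c]\in H_{n}(\bR^{n},\bR^{n}\setminus\{p\};\bF)$ is nonzero.
\end{enumerate}
Conditions (i) and (ii) ensure that the simplices of $f_{\#}\partial c$ miss $p$, so the class in (iii) is defined.

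\begin{lemma}\label{l:cover}
Let $f:C\to\bR^{n}$ be $1$-Lipschitz, and suppose $c$ covers $p$ at scale $\rho\leq\rho_{0}$. Then there is $v\in C$ within distance $2A\rho$ of $V(c)$ such that
\[
|f(v)-p|\leq(K+1)\dist(v,G).
\]
\end{lemma}

\begin{proof}
Let $Q$ be the compact set of points of $C$ within $2A\rho$ of $V(c)$. Suppose instead that
\begin{equation}\label{e:nohole}
(K+1)\dist(v,G)<|f(v)-p|\quad\text{for all }v\in Q.
\end{equation}
Let $\rho_{j}=2^{-j}\rho$ for $j\geq1$. We will construct chains $c_{j}$ that cover $p$ at scale $\rho_{j}$ and lie within $2A(\rho-\rho_{j})$ of $V(c)$. For the inductive step, suppose $c'$ covers $p$ at a scale $r\leq\rho$ and lies within $2A(\rho-r)$ of $V(c)$, as $c$ itself does for $r=\rho$.

Write $c'=a+b$, where $a$ consists of the terms having a vertex $v$ with $|f(v)-p|<Kr$. The simplices of $f_{\#}b$ miss $p$, so $[f_{\#}a]=[f_{\#}c']\neq0$. In particular $a\neq0$. Since $\partial a=\partial c'-\partial b$,
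\begin{equation}\label{e:far}
|f(v)-p|\geq Kr\quad\text{for all }v\in V(\partial a).
\end{equation}
Every $v\in V(a)$ belongs to $Q$ and satisfies $|f(v)-p|<(K+1)r$. By \eqref{e:nohole}, it satisfies $\dist(v,G)<r$. Thus $a$ is in the span of $\cK_{n}(G,r)$, and we may set $c''=S_{r}a$.

The chain $c''$ has mesh at most $r/2$. It lies within $Ar$ of $V(c')$, and hence within $2A(\rho-r/2)$ of $V(c)$. By \eqref{e:far}, the vertices of $\partial c''=S_{r}\partial a$ satisfy $|f(v)-p|\geq(K-A)r\geq Kr/2$. Finally, Lemma \ref{l:homotopy} gives
\[
a-c''=\partial Ha+H\partial a.
\]
If $\sigma=(v_{0},\dots,v_{n-1})$ occurs in $\partial a$, then $f_{\#}H\sigma$ is a chain in the convex set $B(f(v_{0}),(A+1)r)$, which misses $p$ by \eqref{e:far}. Hence $[f_{\#}c'']=[f_{\#}a]\neq0$, and $c''$ covers $p$ at scale $r/2$. This completes the induction.

At every step $a\neq0$, so $Q$ contains points whose images are arbitrarily close to $p$. By compactness $p\in f(Q)$, which contradicts \eqref{e:nohole}.
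\end{proof}

\begin{proof}[Proof of Lemma \ref{l:reduction}]
Suppose $C$ is purely $n$-unrectifiable. Choose a density point $x$ of $\overline{G}$ at which the conclusions of Lemma \ref{l:tangents} and the conditions in (C) hold. Let $Y$ and $(r_{i})$ be as in (C). By Lemma \ref{l:piece}, there are a compact set $\Omega\subseteq\bR^{n}$ of positive measure, $L\geq1$, and a map $g:\Omega\to Y$ that, after rescaling $\Omega$, satisfies
\[
|a-a'|\leq d_{Y}(g(a),g(a'))\leq L|a-a'|.
\]

\begin{enumerate}[(a)]
\item \emph{A grid in $C$.} Fix an integer $N\geq4nLK+2$, and let $\Gamma=\{-N,\dots,N\}^{n}$. Translation is continuous in $L^{1}$, so for small $s>0$ the sets $\Omega-sq$, $q\in\Gamma$, have a common point. Fix $s>0$ and $a$ with $a+s\Gamma\subseteq\Omega$.

Since $(C,d/r_{i},x)$ converges to $Y$, for each large $i$ we can choose points $x_{q}\in C$, $q\in\Gamma$, approximating the points $g(a+sq)$ so well that
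\[
\tfrac12sr_{i}|q-q'|\leq d(x_{q},x_{q'})\leq2Lsr_{i}|q-q'|.
\]
Put $\tau=sr_{i}/(2\sqrt{n})$ and $\rho=4nL\tau$. For large $i$ we have $\rho\leq\rho_{0}$. There is also $R$, independent of $i$, such that all the balls $B(x_{q},2A\rho)$ lie in $B(x,Rr_{i})$.

\item \emph{A map with null image.} The map $x_{q}\mapsto\tau q$ is $n^{-1/2}$-Lipschitz. Extending each coordinate, we get a $1$-Lipschitz map from $C$ to $\bR^{n}$. By Theorem \ref{t:perturb} and Remark \ref{r:applies}, there is a $1$-Lipschitz map $f:C\to\bR^{n}$ such that $f(C)$ has measure zero and $|f(x_{q})-\tau q|\leq\tau$ for all $q\in\Gamma$.

\item \emph{A chain covering a ball.} Triangulate $[-N,N]^{n}$ with vertex set $\Gamma$ and simplices of diameter at most $\sqrt{n}$. Order $\Gamma$ linearly, form the fundamental chain of the triangulation, and let $c$ be its image under $q\mapsto x_{q}$. We claim that $c$ covers every $p\in B(0,\tau)$ at scale $\rho$.

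First, $\mesh c\leq2Lsr_{i}\sqrt{n}=\rho$. Second, a vertex of $\partial c$ has the form $x_{q}$ with $|q|\geq N$, so $|f(x_{q})-p|\geq(N-2)\tau\geq K\rho$. Third, $f_{\#}c$ is the image of the fundamental chain under the piecewise affine map $h$ with $h(q)=f(x_{q})$. Since $|h(u)-\tau u|\leq\tau$ on the cube, the linear homotopy from $h$ to $u\mapsto\tau u$ keeps the boundary of the cube away from $p$. So $h$ has degree one at $p$, and the claim follows.

\item \emph{Counting the holes.} For $v\in C\cap B(x,Rr_{i})\setminus\overline{G}$, let $t(v)=\frac12\dist(v,G)$. Since $x\in\overline{G}$,
\[
B(v,t(v))\subseteq B(x,2Rr_{i})\setminus\overline{G}.
\]
The $5r$-covering theorem gives a countable disjoint subfamily $B(v_{l},t_{l})$ of these balls such that each $B(v,t(v))$ meets some $B(v_{l},t_{l})$ with $t(v)\leq2t_{l}$.

Let $p\in B(0,\tau)\setminus f(C)$, and let $v$ be given by Lemma \ref{l:cover}. Then $v\in B(x,Rr_{i})$, and $v\notin\overline{G}$ because $f(v)\neq p$. For the corresponding $l$,
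\[
|f(v_{l})-p|\leq d(v_{l},v)+2(K+1)t(v)\leq(4K+7)t_{l}.
\]
So the balls $B(f(v_{l}),(4K+7)t_{l})$ cover almost all of $B(0,\tau)$. Comparing volumes and using \eqref{e:adm}, we obtain for large $i$
\[
\frac{\tau^{n}}{(4K+7)^{n}}\leq\sum_{l}t_{l}^{n}\leq D\sum_{l}\mu(B(v_{l},t_{l}))\leq D\mu(B(x,2Rr_{i})\setminus\overline{G}).
\]
\end{enumerate}

The left side is a fixed positive multiple of $r_{i}^{n}$. The right side is $o(\mu(B(x,2Rr_{i})))$ because $x$ is a density point of $\overline{G}$, and hence it is $o(r_{i}^{n})$ by \eqref{e:adm} and \eqref{e:bounded}. This contradiction proves Lemma \ref{l:reduction}, and with it the Main Theorem.
\end{proof}

\section{Proofs of Corollary \ref{c:sets} and Proposition \ref{p:example}}

\begin{proof}[Proof of Corollary \ref{c:sets}]
Let $\mu=\cH^{n}|_{E}$. Its upper $n$-density is finite almost everywhere \cite[2.10.19]{Federer}. Thus $\mu$ is pointwise doubling, and at almost every point \eqref{e:bounded} holds for every sequence. By the Main Theorem, rectifiability implies (1), and (3) implies rectifiability. Since tangent spaces exist almost everywhere, (1) implies (2).

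Assume (2) at a point $x$ where Lemma \ref{l:tangents} applies, and let $Y=\supp\nu$ be a tangent space with $\dim Y\geq n$. By Lemma \ref{l:piece}, $Y$ contains a bi-Lipschitz image $F=g(\Omega)$ of a compact set of positive measure. By \eqref{e:H<mu}, $\cH^{n}|_{F}\ll\nu$. We can therefore choose a density point $a$ of $\Omega$ such that $g(a)$ is a $\nu$-density point of $F$. Since $\nu$ is doubling, the argument for \eqref{e:close} shows that $Y$ and $F$ have the same blow-up limits at $g(a)$. These limits are homeomorphic to $\bR^{n}$ by Remark \ref{r:flat}, and they belong to $\Tan(\mu,x)$ by Lemma \ref{l:tangents}(2). By (2), all tangent spaces at $x$ are then contractible, so (3) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:example}]
Let $m=k+1$. A \emph{tile} of side $\ell$ is a closed $m$-dimensional face of the cubical grid with vertices $\ell\bZ^{m+1}$. To \emph{open} a tile, divide it into $5^{m}$ equal tiles and rotate the central one through a right angle about one of its $(m-1)$-faces. Let $\Pi$ be the periodic polyhedron obtained from $\bR^{m}\times\{0\}$ by opening all its tiles of side $5$ in the same way. Collapsing the rotated tiles and widening the holes, we see that $\Pi$ deformation retracts onto the $(m-1)$-skeleton of a cubical grid in $\bR^{m}$. So the reduced cohomology of $\Pi$ is nonzero in degree $k$ and zero in all other degrees.

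Put $\ell_{j}=5^{-j^{2}}$, and let $P_{0}$ be a tile of side $1$. Given a union $P_{j}$ of tiles of side $\ell_{j}$, divide each of them into tiles of side $5\ell_{j+1}$ and open these, in the same way within each tile of $P_{j}$. Call the result $P_{j+1}$. The rotated tiles are pairwise disjoint and do not lie in any tile of side $5\ell_{j+1}$. Hence $P_{j}$ consists of $\ell_{j}^{-m}$ distinct tiles for every $j$.

The rotations give area-preserving maps $P_{j}\to P_{j+1}$ that move points by at most $2\ell_{j+1}$. So the area measures on $P_{j}$ converge to a measure $\lambda$, and $\lambda$ is the image of area on $P_{j}$ under a map moving points by at most $3\ell_{j+1}$. Let $E_{0}=\supp\lambda$. Comparing with $P_{j}$ at radii between $12\ell_{j+1}$ and $12\ell_{j}$ shows that $\lambda$ is Ahlfors $m$-regular on $E_{0}$.

Let $h_{j}=(\ell_{j-1}\ell_{j})^{1/2}$. The points within $h_{j}$ of the $(m-1)$-skeleton of the grid of side $\ell_{j-1}$ have $\lambda$-measure $O(h_{j}/\ell_{j-1})$, which is summable in $j$. By the Borel--Cantelli lemma, for $\lambda$-a.e. $x$ and all large $j$, the set $P_{j}$ agrees in $B(x,h_{j}/4)$ with a congruent copy of $\ell_{j}\Pi$.

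Fix such an $x$ and let $r_{i}\to0$. After passing to a subsequence, we can choose indices $j=j(i)$ so that $r_{i}/\ell_{j}$ is bounded and $r_{i}/\ell_{j+1}\to\infty$. Then $E_{0}$ is within Hausdorff distance $o(r_{i})$ of $P_{j}$, and $r_{i}=o(h_{j})$. So every tangent space at $x$ is a limit of dilates of $\Pi$ by factors bounded away from zero. Such a limit is isometric either to a dilate of $\Pi$ or to a tangent cone of $\Pi$, and the latter is a contractible polyhedron of dimension $m$. The choice $r_{i}=\ell_{i}$ shows that $\Pi$ itself occurs.

Now let $E=E_{0}\times[0,1]^{n-m}$. This set is Ahlfors $n$-regular, and at almost every point its tangent spaces are the products of those above with $\bR^{n-m}$. They have the required dimension and cohomology. One of them is not homeomorphic to $\bR^{n}$, so $E$ is purely $n$-unrectifiable by Proposition \ref{p:nec}.
\end{proof}

\section{Appendix: Proof of Lemma \ref{l:tangents}}

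Let $x$ be a density point of $C$ and let $r_{i}\to0$. Write $X_{i}=(X,d/r_{i})$, let $C_{i}\subseteq X_{i}$ be the copy of $C$, and let $\mu_{i}=\mu/\mu(B(x,r_{i}))$, regarded as a measure on $X_{i}$. By \eqref{e:adm}, for all $R,\ve>0$ there is $c>0$ such that, for large $i$ and with balls taken in $X_{i}$,
\begin{equation}\label{e:app1}
\mu_{i}(B(x,R))\leq1/c,\qquad\mu_{i}(B(v,\ve))\geq c\quad\text{for }v\in C_{i}\cap B(x,R).
\end{equation}
Since $x$ is a density point, we also have
\begin{equation}\label{e:app2}
\mu_{i}(B(x,R)\setminus C_{i})\to0.
\end{equation}

By \eqref{e:app1}, the cardinality of an $\ve$-separated subset of $C_{i}\cap B(x,R)$ is bounded independently of $i$. Gromov's compactness theorem gives a subsequence along which $(C_{i},x)$ converges to a proper space inside a common complete separable space. Glue $X_{i}$ to this space along $C_{i}$ for each $i$, and take the completion. On each closed ball the measures $\mu_{i}|_{C_{i}}$ are bounded and tight. By Prokhorov's theorem and \eqref{e:app2}, a subsequence of $(\mu_{i})$ converges, so a tangent space exists.

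Conversely, suppose that in some common space $\mu_{i}\to\nu$ and the base points converge to $y$. Let $Y=\supp\nu$. By \eqref{e:app2}, each open ball centered on $Y$ meets $C_{i}$ for large $i$. The bound on separated sets therefore passes to $Y$, which is thus proper. It follows that $Y\cap B(y,R)$ lies within $\ve$ of $C_{i}$ for large $i$. On the other hand, the closed set of points of $B(y,R+\ve)$ at distance at least $\ve$ from $Y$ has $\mu_{i}$-measure tending to zero. By \eqref{e:app1}, $C_{i}\cap B(y,R)$ lies within $2\ve$ of $Y$ for large $i$. Hence $y\in Y$ and $(C_{i},x)\to(Y,y)$. This proves (1).

For (3), let $u\in Y$ and choose $v_{i}\in C_{i}$ converging to $u$. Then
\begin{align*}
\nu(B(u,s))&\geq\limsup_{i}\mu_{i}(B(v_{i},s/2)),\\
\nu(B(u,2s))&\leq\liminf_{i}\mu_{i}(B(v_{i},4s)).
\end{align*}
By \eqref{e:adm}, $\nu$ is doubling with constant $D^{3}$. The lower bound follows from \eqref{e:adm} and \eqref{e:bounded}.

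By (1), $\Tan(\mu,x)$ is the set of limit points of $(C,d/r,x)$ as $r\to0$. It is therefore compact and invariant under rescaling. For the change of base point we use the argument of \cite{Preiss,LeDonne}. Let $U$ range over a countable base for the pointed Gromov--Hausdorff topology, and for integers $j\geq1$ consider the closed sets
\[
F_{U,j}=\{v\in C:(C,d/r,v)\notin U\text{ for all }0<r<1/j\}.
\]
Almost every $x\in C$ is a density point of $C$ and of each $F_{U,j}$ that contains it. Fix such an $x$, let $(Y,y)$ be a tangent space along $(r_{i})$, and let $y'\in Y$. If $(Y,y')\notin\Tan(\mu,x)$, then $x\in F_{U,j}$ for some $j$ and some $U$ containing $(Y,y')$. By \eqref{e:close}, there are points $v_{i}\in F_{U,j}$ whose copies in $C_{i}$ converge to $y'$. Then $(C,d/r_{i},v_{i})\to(Y,y')$, so these spaces lie in $U$ for large $i$. This contradicts the definition of $F_{U,j}$ and proves (2). \qed

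\end{document}
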